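\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\m{\mathfrak{m}}
\newcommand\I{\mathcal{I}}
\newcommand\D{\mathcal{D}}
\newcommand\Kr{\mathcal{K}}
\newcommand\cj{\mathcal{C}}
\newcommand\HH{\mathbf{H}}
\newcommand\KK{\mathbf{K}}
\newcommand\BB{\mathbf{B}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}
\newcommand\Hom{\operatorname{Hom}}

\begin{document}

\title[Box seminorms and joint ergodicity]{Box seminorms and joint ergodicity for polynomial actions of $\F_q[t]$}
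\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find characteristic factors for polynomial multiple ergodic averages over $\F_q[t]$, with no restriction on the characteristic, the degrees, or the number of variables. The averages along $P_1,\dots,P_k$ are shown to be controlled by box seminorms along the subgroups generated by the values of the differences $P_i-P_j$. This determines exactly when the Host--Kra factors are characteristic for all ergodic systems.

Together with a degree lowering argument, the estimate proves the function field form of the joint ergodicity conjecture of Donoso, Koutsogiannis, and Sun, for arbitrary polynomial maps. It also gives positive characteristic versions of the theorems of Frantzikinakis--Kra and Frantzikinakis--Kuca on independent polynomials, including Khintchine-type recurrence for commuting actions. An example shows that both the estimate and the conjecture fail for maps that are polynomial only in the group-theoretic sense.
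\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper studies multiple ergodic averages whose iterates are polynomials over $\F_q[t]$. The main result is a seminorm estimate valid for every such average (Theorem \ref{main}). We then use it to characterize joint ergodicity and to obtain lower bounds for multiple recurrence. The standard facts on box seminorms that we need are gathered in the appendix.

\subsection{Polynomial averages and box seminorms}

Throughout, $q$ is a power of a prime $p$, $R=\F_q[t]$, $V=R^\nu$ for some $\nu\ge1$, and $\Gamma$ is a countable vector space over $\F_p$. We write $\hat\Gamma=\Hom(\Gamma,\F_p)$ and $e(a)=\exp(2\pi i a/p)$. A function is \emph{$1$-bounded} if its modulus is at most $1$.

\begin{definition}[Systems and polynomial maps]\
\begin{itemize}
\item[(i)] A \emph{$\Gamma$-system} is a probability space $(X,\mu)$ with a measure-preserving action $T$ of $\Gamma$. We write $T^\gamma f=f\circ T^\gamma$, and $\I_H$ for the $\sigma$-algebra of sets invariant under a subgroup $H$.
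\item[(ii)] A \emph{polynomial map} $P\colon V\to R^D$ is a map whose coordinates lie in $R[n_1,\dots,n_\nu]$. We let $\langle P\rangle$ be the additive group generated by the elements $P(n)-P(0)$, $n\in V$.
\end{itemize}
\end{definition}

Let $P_1,\dots,P_k\colon V\to R^D$ be polynomial maps, put $P_0=0$, and let $f_1,\dots,f_k$ be bounded functions on an $R^D$-system. By Zorin-Kranich's extension \cite{ZK} of Walsh's theorem \cite{Walsh}, the limit
\begin{equation}\label{avg}
A(f_1,\dots,f_k)\coloneqq\lim_{\ell\to\infty}\E_{n\in\Psi_\ell}\,T^{P_1(n)}f_1\cdots T^{P_k(n)}f_k
\end{equation}
exists in $L^2$ for every F{\o}lner sequence $(\Psi_\ell)$ in $V$, and does not depend on that sequence. The theorem gives no description of the limit. A factor is \emph{characteristic} if \eqref{avg} is unchanged when each $f_j$ is replaced by its conditional expectation on that factor.

\begin{definition}[Box seminorms]
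Put $\Delta_hf=T^hf\cdot\bar f$, and $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_s}$ if $h=(h_1,\dots,h_s)$. For a non-empty list $\HH=(H_1,\dots,H_s)$ of finite subgroups of $\Gamma$, let
\[
[f]_\HH\coloneqq\E_{h\in H_1\times\dots\times H_s}\int\Delta_hf\,d\mu,\qquad \|f\|_\HH\coloneqq[f]_\HH^{1/2^s}.
\]
These quantities are non-negative and decrease as the subgroups grow. For arbitrary subgroups they are defined as the infimum over finite subgroups $H_i'\le H_i$. When all $H_i$ equal $H$ we obtain the Gowers--Host--Kra seminorm $\|f\|_{U^s(H)}$.
\end{definition}

\begin{theorem}[Seminorm control]\label{main}
Let $P_1,\dots,P_k\colon V\to R^D$ be polynomial maps and let $P_0=0$. There is an $s\ge1$ such that for every $\delta>0$ there is a $\delta'>0$ with the following property. If $f_1,\dots,f_k$ are $1$-bounded functions on an $R^D$-system and $\|A(f_1,\dots,f_k)\|_2\ge\delta$, then
\[
\|f_j\|_{\KK_j}\ge\delta'\qquad(1\le j\le k),
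\]
where the list $\KK_j$ consists of $s$ copies of each group $\langle P_i-P_j\rangle$ with $0\le i\le k$, $i\ne j$.
\end{theorem}

Over $\Z$, Bergelson \cite{PET} evaluated polynomial averages in weakly mixing systems. Host and Kra \cite{HK} and Leibman \cite{Leibman} showed that the Host--Kra factors are characteristic for a single transformation. For $\Z^D$-actions, the estimates of \cite{DKS,DFKS} involve subgroups built from leading coefficients. Frantzikinakis and Kuca \cite{FK,FK2} improved on these for iterates of the form $T_j^{p_j(n)}$ by a technique called seminorm smoothing. Other rings of characteristic zero are treated in \cite{BF}.

Less is known over $\F_q[t]$. Multiple recurrence was proved in \cite{BLM}, and linear averages with coefficients in $\F_p$ were analyzed in \cite{BTZ2}. The case $k=1$ of \eqref{avg} is governed by the equidistribution theory of Bergelson and Leibman \cite{BL}; see also \cite{AB}, and \cite{LL} for pointwise convergence. We know of no earlier description of characteristic factors for $k\ge2$ and unrestricted degrees.

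In this setting leading coefficients are inadequate even for a single action. For instance, the non-additive part of $P(n)=n^{p^2+p}+n$ takes values in the subgroup of $p$-th powers, which has infinite index, whereas $\langle P\rangle$ has finite index (by Lemma \ref{weyl}).

Recall that the Host--Kra factor $Z^{\le s}(X)$ of an ergodic $\Gamma$-system is defined by the property that $\E(f|Z^{\le s}(X))=0$ if and only if $\|f\|_{U^{s+1}(\Gamma)}=0$. An ergodic system is \emph{Abramov of order $\le s$} if it is generated by functions $f$ with $\Delta_hf=1$ for all $h\in\Gamma^{s+1}$.

\begin{corollary}[Characteristic factors]\label{hk}
For polynomial maps $P_0=0,P_1,\dots,P_k\colon V\to R^D$, the following are equivalent.
\begin{itemize}
\item[(i)] Each $\langle P_i-P_j\rangle$, $0\le i<j\le k$, has finite index in $R^D$.
\item[(ii)] For some $s$, the factor $Z^{\le s}(X)$ is characteristic in every ergodic system $X$.
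\item[(iii)] Every ergodic system has a characteristic factor that is a factor of an Abramov system of finite order.
\item[(iv)] In every weakly mixing system, $A(f_1,\dots,f_k)=\prod_j\int f_j\,d\mu$ for all bounded $f_j$.
\end{itemize}
\end{corollary}

\subsection{Joint ergodicity and recurrence}

The sequences $T^{P_1(n)},\dots,T^{P_k(n)}$ are \emph{jointly ergodic} if $A(f_1,\dots,f_k)=\prod_j\int f_j\,d\mu$ for all bounded $f_j$. When $k=1$ we call the sequence \emph{ergodic}. Extending a theorem of Berend and Bergelson \cite{BB}, Donoso, Koutsogiannis, and Sun \cite{DKS} conjectured the following criterion for polynomial maps $\Z^\nu\to\Z^D$. The case of iterates $T_j^{p_j(n)}$ with $p_j\in\Z[n]$ was proved in \cite{FK2}. We prove the criterion over $\F_q[t]$, for all polynomial maps; we do not treat $\Z$ here.

\begin{theorem}[Joint ergodicity criterion]\label{je}
Let $P_1,\dots,P_k\colon V\to R^D$ be polynomial maps and let $X$ be an $R^D$-system. Then $T^{P_1(n)},\dots,T^{P_k(n)}$ are jointly ergodic if and only if
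\begin{itemize}
\item[(i)] $T^{P_i(n)-P_j(n)}$ is ergodic on $X$ for all $1\le i<j\le k$, and
\item[(ii)] $T^{P_1(n)}\times\dots\times T^{P_k(n)}$ is ergodic on $X^k$.
\end{itemize}
\end{theorem}

Linear independence is too weak a condition in characteristic $p$, since the pair $(n,n^p)$ takes values in a subgroup of $R^2$ of infinite index. We call $P_1,\dots,P_k\in R[n_1,\dots,n_\nu]$ \emph{independent} if $\langle(P_1,\dots,P_k)\rangle$ has finite index in $R^k$. A character of $R$ is \emph{rational} if it vanishes on a non-zero ideal. For an $R$-action $T$ and a subgroup $\Sigma\le\hat R$, let $\Kr_\Sigma(T)$ be the factor spanned by the eigenfunctions with eigenvalue in $\Sigma$.

\begin{theorem}[Independent polynomials]\label{indep}
The polynomials $P_1,\dots,P_k$ are independent if and only if there is a countable group $\Sigma\le\hat R$ with the following property. For all commuting measure-preserving $R$-actions $T_1,\dots,T_k$ and all bounded $f_j$, the limit of the averages of $\prod_jT_j^{P_j(n)}f_j$ is unchanged when any $f_j$ is replaced by $\E(f_j|\Kr_\Sigma(T_j))$.

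Suppose that the $P_j-P_j(0)$ are linearly independent over $\F_q(t)$ and that each of their monomials has some exponent prime to $p$. Then the $P_j$ are independent, and $\Sigma$ can be taken to be the group of rational characters.
\end{theorem}

\begin{corollary}[Large intersections]\label{khin}
Let $P_1,\dots,P_k$ be independent with $P_j(0)=0$, and let $T_1,\dots,T_k$ be commuting measure-preserving $R$-actions. For every measurable set $B$ and every $\eps>0$, the set of $n\in V$ with
\[
\mu\bigl(B\cap T_1^{-P_1(n)}B\cap\dots\cap T_k^{-P_k(n)}B\bigr)>\mu(B)^{k+1}-\eps
\]
is syndetic.
\end{corollary}

No ergodicity is assumed in these two statements. They apply, for example, to $n^{r_1},\dots,n^{r_k}$ for any distinct exponents prime to $p$. Their integer counterparts are due to Frantzikinakis and Kra \cite{FKra} for one transformation and to Frantzikinakis and Kuca \cite{FK} for several.

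\subsection{An example}\label{ex}

The statements above mention only the additive groups of $V$ and $R^D$. One might therefore expect them to hold for any map that is annihilated by finitely many difference operators. This is not so.

Let $V_0=\bigoplus_{i\ge1}\F_3$ and $\Gamma=V_0\otimes V_0$. Both are isomorphic as groups to $\F_3[t]$, and $Q(n)=n\otimes n$ has vanishing third differences. Let $\zeta$ generate $\F_4^\times$, and let $M$ be the countable group of continuous functions $\hat V_0\to\F_4$. An element $\gamma\in\Gamma$ acts on $M$ through multiplication by the function $\xi\mapsto\zeta^{(\xi\otimes\xi)(\gamma)}$. Let $X$ be the Pontryagin dual of $M$, with Haar measure and the dual action.

\begin{proposition}\label{counter}
The system $X$ is weakly mixing, and the sequences $T^{Q(n)}$, $T^{2Q(n)}$ and $T^{Q(n)}\times T^{2Q(n)}$ are ergodic. However, $T^{Q(n)}$ and $T^{2Q(n)}$ are not jointly ergodic.
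\end{proposition}

Thus Theorem \ref{je} fails for the pair $Q,2Q$. So does Theorem \ref{main}, since $\langle Q\rangle$ acts ergodically and the Host--Kra factors of $X$ are trivial.

\section{Overview of the argument}

Every polynomial map without constant term is a sum of terms $\phi_r(n^r)$, where $\phi_r$ is additive and the monomial $n^r$ is not a $p$-th power. Fix the function $f$ that is to be estimated, and normalize its iterate to be zero. We prove Theorem \ref{main} for functions $f$ invariant under a subgroup $N$, by induction on the number of groups $\phi_r(R)$ not contained in $N$. There are three steps.

\begin{itemize}
\item In Section \ref{span-sec} we show that boundedly many generic members of a family of additive polynomials together span a finite index subgroup of each coefficient group. This is where the ring structure is used.
\item In Section \ref{pet-sec} we control $f$ by a box seminorm whose directions are groups $\phi_r(R)\not\le N$. The other functions need not be $N$-invariant, so one cannot simply reduce modulo $N$. We therefore run PET induction twice: once to remove the other functions altogether, and once more in $\Gamma/N$.
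\item In Section \ref{exch-sec} we show that a direction $H$ in such an estimate may be exchanged for any list of directions that controls $(N+H)$-invariant functions. The induction hypothesis supplies such a list.
\end{itemize}

The last step serves the same purpose as seminorm smoothing \cite{FK,FK2}, and shares with it the use of dual functions. It differs in that it never transfers control from one function to another, and so requires no relation between the iterates.

In Section \ref{low-sec} we pass from Gowers--Host--Kra seminorms to eigenfunctions by degree lowering. The applications are deduced in Section \ref{app-sec}.

\section{Analysis of the example}

We prove Proposition \ref{counter}. Let $\chi_a$ be the character of $X$ given by $a\in M$. Then $T^{Q(n)}\chi_a=\chi_{u_na}$, where $u_n(\xi)=\zeta^{\xi(n)^2}$.

A non-zero $a\in M$ is nowhere zero on some coset of $W^\perp$, with $W\le V_0$ finite. If $u_na=u_{n'}a$ or $u_n^2a=u_{n'}^2a$, then $\xi(n-n')\xi(n+n')$ vanishes on this coset. A non-constant affine function vanishes on only a third of the coset, so $n'\in\pm n+W$. Hence the maps $n\mapsto u_na$ and $n\mapsto u_n^2a$ have fibres of bounded size. By orthogonality of characters, the three sequences in the proposition are ergodic. All non-zero orbits in $M$ are infinite, so $X$ is weakly mixing.

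On the other hand, $u_n$ takes only the values $1$ and $\zeta$, so $u_n^2+\zeta^2u_n=\zeta$. Therefore
\[
T^{Q(n)}\chi_{\zeta^2}\cdot T^{2Q(n)}\chi_1=\chi_\zeta
\]
for every $n$, although $\chi_{\zeta^2}$ and $\chi_1$ have mean zero. \qed

\section{Spanning subgroups: the role of primitive exponents}\label{span-sec}

Let $R_\ell$ be the finite group of elements of $R$ of degree less than $\ell$. We write $\m_n$ for the limit of the averages over $n\in R_\ell^\nu$ along a fixed non-principal ultrafilter. This is a translation-invariant mean, and so is any iterate such as $\m_h\m_n$.

Let $\m$ be any invariant mean, $W$ a finite subgroup, $(a_n)$ a bounded family in a Hilbert space, and $\|b\|\le1$. Replacing $a_n$ by $\E_{h\in W}a_{n+h}$ and applying Cauchy--Schwarz gives the van der Corput inequality
\begin{equation}\label{vdc}
|\m_n\langle a_n,b\rangle|^2\le\E_{h\in W}\,\m_n\langle a_{n+h},a_n\rangle .
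\end{equation}

\begin{definition}[Normal polynomials]
A monomial $x^r$ in finitely many variables is \emph{primitive} if some exponent is prime to $p$. A \emph{normal polynomial} with values in $\Gamma$ is a finite formal sum $P(x)=\sum_r\phi_r(x^r)$ over primitive monomials, with \emph{coefficients} $\phi_r\in\Hom(R,\Gamma)$. We put
\[
K(P)\coloneqq\sum_r\phi_r(R).
\]
If the variables are split as $x=(n,z)$, the \emph{degree} in $n$ of a monomial is the sum of the base $p$ digits of the exponents of the $n$-variables. The degree of $P$ is the largest degree of a monomial with non-zero coefficient, and $\deg0=0$.
\end{definition}

Since $cx^{p^jr}$ is an additive function of $x^r$, every polynomial map without constant term is given by a normal polynomial, and $\langle P\rangle\le K(P)$. This way of writing polynomials is standard; see \cite{BL,LL}.

By Lucas's theorem, $(n+h)^r$ is a combination with non-zero coefficients of exactly those $n^ah^{r-a}$ for which every digit of $a$ is at most the corresponding digit of $r$. If $n^rz^b$ is primitive then so is $n^ah^{r-a}z^b$, and the latter monomial determines the former. With $\partial_hP(n)\coloneqq P(n+h)-P(n)$, this gives the following.

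\begin{lemma}[Shifts]\label{lucas}
Let $P$ be a normal polynomial in $(n,z)$. Then $P(n+h)$ is a normal polynomial in $(n,z,h)$, and its coefficients are integer multiples of coefficients of $P$. Its terms that do not involve $h$ are those of $P$, and the remaining terms form $\partial_hP$. A term of $P$ of degree $d\ge1$ in $n$ contributes to $\partial_hP$ only terms of degree less than $d$. At least one of these has degree $d-1$, with coefficient multiplied by a unit of $\F_p$. \qed
\end{lemma}

\begin{lemma}[Generic spanning]\label{span}
Fix a finite set of primitive monomials in $(n,z)\in R^\nu\times R^\rho$, each of degree one in $n$. There is a $\kappa$ such that for every $\eps>0$ and all sufficiently large $\ell$ there is a non-zero $g\in R$ with the following property. For all but a fraction $\eps$ of the tuples $z^1,\dots,z^\kappa\in R_\ell^\rho$, every normal polynomial $L$ supported on these monomials satisfies
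\[
\sum_{l=1}^\kappa L(R^\nu,z^l)\supseteq\phi(gR)\quad\text{for each coefficient $\phi$ of $L$.}
\]
\end{lemma}

\begin{proof}
Each monomial involves exactly one coordinate of $n$. We may treat the coordinates separately, setting the others to zero, so assume that $\nu=1$. The monomials are then $n^{p^j}z^b$, with $(j,b)$ in a finite set $S$.

Every $x\in R$ is uniquely of the form $\sum_{0\le c<p^j}t^cx_c^{p^j}$ with $x_c\in R$. The map $\lambda_j(x)=(x_c)_c$ is an additive bijection $R\to R^{p^j}$, and $\lambda_j(n^{p^j}x)=n\lambda_j(x)$. Put $\kappa=\sum_{(j,b)\in S}p^j$ and
\[
v(z)=(\lambda_j(z^b))_{(j,b)\in S}\in R^\kappa .
\]
After applying the bijections $\lambda_j$, the additive map
\begin{equation}\label{addmap}
(n_1,\dots,n_\kappa)\mapsto\Bigl(\sum_ln_l^{p^j}(z^l)^b\Bigr)_{(j,b)\in S}
\end{equation}
becomes the $R$-linear map $\sum_ln_lv(z^l)$. Let $J$ be the largest $j$ that occurs. If $d=\det(v(z^1),\dots,v(z^\kappa))$ is non-zero, the image of \eqref{addmap} therefore contains $(d^{p^J}R)^S$. We take $g$ to be the product of the finitely many non-zero values of $d^{p^J}$. It remains to show that $d$ is rarely zero.

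Write $z_i=\sum_{c<p^J}t^cw_{i,c}^{p^J}$. The coordinates of $\lambda_j(z^b)$ are polynomials over $R$ in the $w_{i,c}$, and for each $i$ they are homogeneous of degree $b_ip^{J-j}$ in $(w_{i,c})_c$. By primitivity, the vector $b/p^j$ determines $(j,b)$. Thus different blocks of $v$ have different multidegrees.

The coordinates within one block are linearly independent over $\F_q(t)$. This is clear if $j=0$. If $j>0$, some $b_i$ is prime to $p$. Taking $z_i=t^a$ for $0\le a<p^j$, and the other coordinates of $z$ equal to $1$, then makes $\lambda_j(z^b)$ a non-zero multiple of each basis vector in turn.

Hence all coordinates of $v$ are linearly independent, and $d$ is a non-zero polynomial in the $w$-variables. When the $z^l$ are uniform in $R_\ell^\rho$, these variables are independent and uniform on sets whose sizes tend to infinity with $\ell$. The Schwartz--Zippel lemma completes the proof.
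\end{proof}

A first consequence is a form of Weyl's theorem. Results of this kind are known \cite{BL}, but we include the short proof because we need the uniformity in $g$.

\begin{lemma}[Equidistribution]\label{weyl}
Fix a finite set of primitive monomials $n^r$. For every $\delta>0$ there is a non-zero $g\in R$ such that, if $\alpha_r\in\hat R$ and $|\m_ne(\sum_r\alpha_r(n^r))|\ge\delta$, then every $\alpha_r$ vanishes on $gR$. Consequently $\langle P\rangle$ has finite index in $K(P)$ for every normal polynomial $P$.
\end{lemma}

\begin{proof}
We may assume that the set contains $n_1,\dots,n_\nu$, which are the only primitive monomials of degree one. We induct on the number of other monomials. If there are none, we are averaging a character and the claim is clear.

Otherwise let $n^r$ have maximal degree $d\ge2$, and let $\psi$ denote the phase. Let $L(n,h)$ be the part of $\partial_{h_1}\cdots\partial_{h_{d-1}}\psi$ of degree one in $n$; the rest does not depend on $n$. By Lemma \ref{lucas}, some coefficient of $L$ is a unit multiple of $\alpha_r$. Applying \eqref{vdc} $d-1$ times shows that $L(\cdot,h)$ vanishes identically for at least a fraction $\delta^{2^{d-1}}$ of the $h\in R_\ell^{\nu(d-1)}$. Lemma \ref{span} with $\eps<\delta^{\kappa2^{d-1}}$ now gives $\alpha_r(gR)=0$, for some $g\neq0$ independent of the characters.

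The function $e(\alpha_r(n^r))$ is thus a combination of characters of $V/gV$. We can replace it by one of these, at the cost of dividing $\delta$ by $|V/gV|$. This changes the linear terms only by characters that vanish on $gR$, and the induction hypothesis applies.

For the last claim, a character $\xi$ of $K(P)$ is determined by the $\xi\circ\phi_r$. If $\xi$ vanishes on $\langle P\rangle$, the case $\delta=1$ leaves only finitely many possibilities for these.
\end{proof}

\section{A first estimate: the role of invariance}\label{pet-sec}

In this section and the next, $P_1,\dots,P_k$ are normal polynomials on $V$ with values in $\Gamma$, $\Phi$ is the set of their coefficients, and
\[
\Lambda(f_0,\dots,f_k)\coloneqq\m_n\int f_0\prod_{i=1}^kT^{P_i(n)}f_i\,d\mu .
\]

\begin{definition}[Control at a level]
Let $N\le\Gamma$. A non-empty list $\HH$ of subgroups \emph{controls at level $N$} if for every $\delta>0$ there is a $\delta'>0$ such that the following holds in every $\Gamma$-system. If $f_0,\dots,f_k$ are $1$-bounded, $f_0$ is $N$-invariant, and $|\Lambda(f_0,\dots,f_k)|\ge\delta$, then $[f_0]_\HH\ge\delta'$.
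\end{definition}

\begin{proposition}[Control by coefficient groups]\label{pet}
Suppose that $K(P_i)\not\le N$ for every $i$. Then some list of groups $\phi(R)$, with $\phi\in\Phi$ and $\phi(R)\not\le N$, controls at level $N$.
\end{proposition}

We use Bergelson's PET induction \cite{PET}, keeping track of coefficients in the spirit of \cite{DKS,DFKS}. A \emph{configuration} consists of a finite family of normal polynomials $D_\alpha(n,z)$ with a distinguished member $D_*=0$, a $1$-bounded function $g_\alpha$ for each member, and a mean in the parameter $z$. Its \emph{value} is the modulus of the mean in $z$ of
\[
\m_n\int\prod_\alpha T^{D_\alpha(n,z)}g_\alpha\,d\mu .
\]
Degrees are taken in $n$.

Choose an index $\beta$ and a set $B\not\ni*$ of indices $\alpha$ with $\deg(D_\alpha-D_\beta)=0$. Translate the integrand by $-D_\beta(n)$, so that the factors indexed by $B$ no longer depend on $n$. Then apply \eqref{vdc} and translate by $D_\beta(n+h)$. This \emph{step at $\beta$} deletes $B$ and replaces each other index $\alpha$ by two descendants,
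\begin{equation}\label{step}
D_{\alpha^+}=D_\alpha(n+h),\qquad D_{\alpha^-}=D_\alpha(n)+\partial_hD_\beta(n),
\end{equation}
which carry the functions $g_\alpha$ and $\bar g_\alpha$. The new distinguished index is $*^+$, and the new value is at least the square of the old one. The new parameter $h$ may be averaged over any finite subgroup, or with $\m_h$.

By Lemma \ref{lucas}, both descendants contain all the terms of $D_\alpha$, and the two summands of $D_{\alpha^-}$ have no monomial in common. So if all coefficients are integer multiples of elements of $\Phi$, this remains true after a step.

\begin{lemma}[Termination]\label{term}
Consider steps on a finite family in which $B$ consists of all members $\alpha$ with $\deg(D_\alpha-D_\beta)=0$.
\begin{itemize}
\item[(i)] A family with no distinguished member can be emptied in finitely many steps.
\item[(ii)] If the family contains $D_*=0$ and $d=\max_\alpha\deg D_\alpha\ge2$, then this maximum can be lowered in finitely many steps, each at a member of degree $d$.
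\end{itemize}
\end{lemma}

\begin{proof}
Let $d$ bound the degrees of all differences of members. Given $\beta$, put $E_\alpha=D_\alpha-D_\beta$. Let $w_j$ be the number of classes, modulo polynomials of degree less than $j$, among the $E_\alpha$ of degree exactly $j$.

Up to a common translation, the step at $\beta$ produces the polynomials $E_\alpha(n)$ and $E_\alpha(n+h)$ for those $\alpha$ with $\deg E_\alpha\ge1$. These two polynomials lie in the same class. If any remain, choose $E_\gamma$ of least degree $j\ge1$ and make the next step at $\gamma^-$. Then $w_j$ drops by one and $w_{j+1},\dots,w_d$ are unchanged. So $(w_d,\dots,w_1)$ decreases lexicographically, which proves (i).

For (ii), start with $\deg D_\beta=d$, so that $\deg E_*=d$. If $j<d$, then $D_{\gamma^-}$ again has degree $d$. The same holds if $j=d$ and $w_d\ge2$, provided we choose $E_\gamma$ outside the class of $E_*$. If $j=d$ and $w_d=1$, all members of the new family have degree less than $d$.
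\end{proof}

\begin{proof}[Proof of Proposition \ref{pet}]
Let $f_0$ be $N$-invariant and $|\Lambda|\ge\delta$. Begin with the configuration $0,P_1,\dots,P_k$. Below, $C$ denotes constants depending only on the polynomials and $N$.

\emph{Removing $f_1,\dots,f_k$.} Apply Lemma \ref{term}(i) to the descendants of $P_1,\dots,P_k$. Carry the descendants of $*$ along without ever deleting one, and average each new parameter with $\m_h$. We obtain
\begin{equation}\label{phase1}
\delta^C\le\Bigl|\m_y\int\prod_\alpha T^{D_\alpha(y)}g_\alpha\,d\mu\Bigr|,
\end{equation}
where $y$ comprises $n$ and all the parameters, $\m_y$ is an invariant mean, and each $g_\alpha$ is $f_0$ or $\bar f_0$.

Each step was made at a descendant $D_\beta$ of some $P_i$. It contains a term of $P_i$ that is non-zero modulo $N$, so $D_{*^-}=\partial_hD_\beta$ is non-zero modulo $N$. Descendants retain the terms of their ancestors. Hence every $D_\alpha$ in \eqref{phase1} with $\alpha\ne*$ is non-zero modulo $N$.

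\emph{Linearizing.} All functions in \eqref{phase1} are $N$-invariant, so we may pass to the $\Gamma/N$-system $(X,\I_N)$ and reduce the coefficients modulo $N$. Regard the whole of $y$, which ranges over a power $V'$ of $R$, as the main variable. Every $D_\alpha$ with $\alpha\ne*$ now has positive degree. Steps at members of degree at least two preserve this property, by \eqref{step} and Lemma \ref{lucas}.

Apply Lemma \ref{term}(ii) until all these degrees equal one, this time averaging the new parameters $z$ over $R_\ell^\rho$, with $\ell$ to be chosen. The non-distinguished members become $L_\alpha(y,z)+c_\alpha(z)$, $1\le\alpha\le s$, where all monomials of $L_\alpha$ have degree one in $y$. Each $L_\alpha$ has a coefficient that is a unit multiple of some $\phi_\alpha\in\Phi$ with $\phi_\alpha(R)\not\le N$. By Lemma \ref{linear},
\[
\delta^C\le\E_{z\in R_\ell^\rho}\,[f_0]_{L_1(V',z),\dots,L_s(V',z)} .
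\]

\emph{Concatenating.} Let $\kappa$ be large enough for Lemma \ref{span} to apply to each $L_\alpha$. Lemma \ref{concat} gives
\[
\delta^C\le\E_{z^1,\dots,z^M}[f_0]_{\HH(z^1,\dots,z^M)},
\]
where each entry of the list has the form $\sum_{l\in J}L_\alpha(V',z^l)$ with $|J|\ge\kappa$. The pairs $(\alpha,J)$, like $C$ and $M$, do not depend on $\delta$ or $\ell$.

Take $\ell$ large in terms of $\delta$. By Lemma \ref{span} there is a tuple for which $[f_0]_{\HH(z^1,\dots,z^M)}\ge\delta^C/2$ and each entry contains the corresponding $\phi_\alpha(gR)$ modulo $N$. Here $g\ne0$ does not depend on the system or the functions. Since $gR$ has finite index in $R$, Lemma \ref{basic} lets us replace each entry by $\phi_\alpha(R)$.
\end{proof}

\section{Exchanging a direction: the role of dual functions}\label{exch-sec}

Let $\cj$ denote complex conjugation. Given a family $(u_h)$ indexed by $s$-tuples $h$, and two such tuples $h^0,h^1$, we write
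\[
\square u\coloneqq\prod_{\omega\in\{0,1\}^s}\cj^{|\omega|}u_{h^\omega},\qquad h^\omega=(h_1^{\omega_1},\dots,h_s^{\omega_s}).
\]
We also put $\one\cdot h=h_1+\dots+h_s$, and $\E_{h\in\HH}$ denotes the average over the product of the entries of $\HH$.

Fix $1$-bounded functions in all positions of $\Lambda$ except the $j$-th. Then $\Lambda=\int f_jF_j\,d\mu$ for a $1$-bounded function $F_j$, the \emph{dual function} at position $j$. It is the limit of the averages of $\prod_{i\ne j}T^{P_i(n)-P_j(n)}f_i$, where $P_0=0$. The next lemma is the dual--difference interchange of Peluse and Prendiville \cite{Peluse,PP}.

\begin{lemma}[Interchange]\label{inter}
Let $F=\E(F_j|\I_N)$, let $\HH$ be a list of $s\ge0$ finite subgroups, and let the $u_h$ be $1$-bounded and $N$-invariant. Then
\[
\Bigl|\E_{h\in\HH}\int\Delta_hF\cdot u_h\,d\mu\Bigr|^{2^s}\le\E_{h^0,h^1\in\HH}\,|\Lambda(f_0',\dots,f_k')|,
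\]
where $f_j'=\square u$ and $f_i'=\square(T^{\one\cdot h}f_i)$ for $i\ne j$.
\end{lemma}

\begin{proof}
The case $s=0$ is an identity. In general, $\Delta_hF$ is the product of $T^{\one\cdot h}F$ and of $N$-invariant $1$-bounded factors, each independent of some $h_a$. We may therefore replace $T^{\one\cdot h}F$ by $T^{\one\cdot h}F_j$. Expand $F_j$ as a mean in $n$, apply \eqref{boxcs} for fixed $n$ and $x$, and use Jensen's inequality.
\end{proof}

\begin{proposition}[Exchange]\label{exch}
Let $\HH$ be a non-empty list. If $(\HH,H)$ controls at level $N$ and $\KK$ controls at level $N+H$, then $(\HH,\KK)$ controls at level $N$.
\end{proposition}

\begin{proof}
Let $s$ be the length of $\HH$. Suppose that $f_0$ is $N$-invariant and $|\Lambda(f_0,\dots,f_k)|\ge\delta$. Put $F=\E(F_0|\I_N)$, so that $\Lambda(g,f_1,\dots,f_k)=\int gF\,d\mu$ for all bounded $N$-invariant $g$.

Given a $1$-bounded $N$-invariant $g$, put $u_h=\E(\Delta_hg|\I_H)$. For a bounded function $a$ and a list $\HH'$ of finite subgroups of the entries of $\HH$, set
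\[
\Theta_{\HH'}(a)\coloneqq\E_{h\in\HH'}\int\Delta_ha\cdot\bar u_h\,d\mu=\lim_{W\uparrow H}\E_{m\in W}[a\cdot T^m\bar g]_{\HH'},
\]
where $W$ runs through the finite subgroups of $H$. The second expression shows that $\Theta_{\HH'}(a)$ decreases to a limit $\Theta(a)$ as $\HH'$ grows, and that $\Theta^{1/2^s}$ is a seminorm. Note that $\Theta(g)=[g]_{\HH,H}$.

\emph{Step 1: for each $\theta>0$ there is a $\theta'>0$ such that $\Theta(F)\ge\theta$ implies $[g]_{\HH,\KK}\ge\theta'$.}

Fix lists $\HH',\KK'$ of finite subgroups of the entries of $\HH,\KK$. Lemma \ref{inter} gives
\[
\E_{h^0,h^1\in\HH'}|\Lambda(\square\bar u,f_1',\dots,f_k')|\ge\theta^{2^s}.
\]
The function $\square\bar u$ is $(N+H)$-invariant. By the hypothesis on $\KK$, and since box seminorms are non-negative,
\begin{equation}\label{cube}
\E_{h^0,h^1\in\HH'}[\square u]_{\KK'}\ge\theta_1
\end{equation}
for some $\theta_1>0$ independent of the system, the functions, $\HH'$ and $\KK'$.

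Write $h=h^0$. The left side of \eqref{cube} is an average, over $h^1$, $v\in\KK'$ and $x\in X$, of
\[
\E_h\,\Delta_vu_h(x)\prod_{a=1}^sb_a,
\]
where $b_a$ is $1$-bounded and independent of $h_a$. Now $u_h$ is a bounded $L^2$ limit of the averages $\E_{m\in W}\Delta_hT^mg$. Hence $\Delta_vu_h$ is a limit of averages, over tuples $\mathbf m=(m_\eta)$ in $H$, of $\Delta_hg_{v,\mathbf m}$. Here
\[
g_{v,\mathbf m}=\prod_{\eta\in\{0,1\}^r}\cj^{r-|\eta|}T^{\eta\cdot v+m_\eta}g
\]
and $r$ is the length of $\KK$. We absorb all factors of $\Delta_hg_{v,\mathbf m}$ except $T^{\one\cdot h}g_{v,\mathbf m}$ into the $b_a$. Then \eqref{boxcs} and Jensen's inequality give
\[
\theta_1^{2^s}\le\sup_{\mathbf m}\E_{v\in\KK'}[g_{v,\mathbf m}]_{\HH'}.
\]
The average on the right is a box inner product along $(\HH',\KK')$ of translates of $g$ and $\bar g$. By \eqref{gcs} it is at most $[g]_{\HH',\KK'}$. Taking the infimum over $\HH'$ and $\KK'$ completes this step.

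\emph{Step 2: $F$ is close to a structured function.} Apply Lemma \ref{reg} to $F$, in the system $(X,\I_N)$ and for the list $(\HH,\KK)$, with $\eps$ and $\eta$ to be chosen. We obtain $M\le M_0$ and a decomposition $F=G+G'+2g$ with
\[
G\in M\D_{\HH,\KK},\quad |G|,|g|\le1,\quad |G'|\le2,\quad\|G'\|_2\le\eps,\quad[g]_{\HH,\KK}\le\eta(M).
\]
Define $\Theta$ using this $g$.

For finite $\HH',\KK'$ and any $m$, Lemma \ref{dual} gives $[G\cdot T^m\bar g]_{\HH'}=\int T^m\bar g\cdot GD\,d\mu$ for some $D\in\D_{\HH'}$. Moreover $GD\in M\D_{\HH',\KK'}$. It follows that $\Theta(G)\le M\|g\|_{\HH,\KK}$. Also $\Theta(G')\le2^{2^s}\eps$. By the triangle inequality,
\begin{equation}\label{tri}
2[g]_{\HH,H}^{1/2^s}\le\Theta(F)^{1/2^s}+(M\|g\|_{\HH,\KK})^{1/2^s}+2\eps^{1/2^s}.
\end{equation}
By Step 1, we can make the right side as small as we wish by the choice of $\eps$ and $\eta$. Since $(\HH,H)$ controls at level $N$, we may therefore choose them, in terms of $\delta$, so that
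\[
\Bigl|\int F\bar g\,d\mu\Bigr|\le\frac{\delta^2}{100},\qquad M\|g\|_{\HH,\KK}\le\frac{\delta^2}{100},\qquad\eps\le\frac{\delta^2}{100}.
\]
Then $2\|g\|_2^2=\int(F-G-G')\bar g\,d\mu\le3\delta^2/100$, so $2\|g\|_2\le\delta/4$. Finally,
\[
\delta\le\Bigl|\int f_0F\,d\mu\Bigr|\le M_0\|f_0\|_{\HH,\KK}+\eps+\delta/4,
\]
and hence $\|f_0\|_{\HH,\KK}\ge\delta/(2M_0)$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Keep the setting of Section \ref{pet-sec}, and call a non-empty list \emph{good} if its entries are among $K(P_1),\dots,K(P_k)$. We claim that for every $N\le\Gamma$ some good list controls at level $N$. We induct on the number of $\phi\in\Phi$ with $\phi(R)\not\le N$.

If some $K(P_i)$ is contained in $N$, then $[f_0]_{K(P_i)}=\|f_0\|_2^2\ge|\Lambda|^2$ for $N$-invariant $f_0$, and the claim holds. This includes the base case.

Otherwise Proposition \ref{pet} gives a list $(H_1,\dots,H_s)$ that controls at level $N$, where each $H_a$ is a group $\phi(R)\not\le N$. By Lemma \ref{basic}(i) we may append $K(P_1)$ to this list. By induction, some good list controls at level $N+H_a$ for each $a$. Proposition \ref{exch} replaces $H_1,\dots,H_s$ by these lists one at a time, which proves the claim.

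Now let the $P_i$ and $f_i$ be as in the theorem. Absorbing constant terms into the $f_i$, we may assume that the $P_i$ are normal. Put $f_0=\overline{A(f_1,\dots,f_k)}$. Then
\[
\delta^2\le\m_n\int f_j\prod_{i\ne j}T^{P_i(n)-P_j(n)}f_i\,d\mu .
\]
Apply the claim with $N=0$ to the polynomials $P_i-P_j$, $i\neq j$. Since $\langle P_i-P_j\rangle\le K(P_i-P_j)$, the theorem follows from Lemma \ref{basic}(i) and (ii).
\end{proof}

From now on we assume that $P_j(0)=0$ for all $j$, which affects none of the remaining statements.

\begin{proof}[Proof of Corollary \ref{hk}]
Theorem \ref{main} and Lemma \ref{basic}(iii) show that (i) implies (ii).

For an action of a countable abelian group of bounded exponent, $Z^{\le s}(X)$ is a factor of an Abramov system of order $\le s$. This is due to Candela, Gonz\'alez-S\'anchez, and Szegedy \cite{CGSS} for vector spaces over $\F_p$, and to Jamneshan, Shalom, and Tao \cite[Theorem 1.10]{JST} in general. So (ii) implies (iii).

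A factor of an Abramov system of order $\le s$ coincides with its own factor $Z^{\le s}$ \cite[Appendix A]{BTZ}, and is therefore trivial if it is weakly mixing. So (iii) implies (iv).

Finally, suppose that $K=\langle P_i-P_j\rangle$ has infinite index for some $i<j$. The Bernoulli system $\{\pm1\}^{R^D/K}$ is weakly mixing, and a coordinate function $f$ is $K$-invariant with mean zero. Put $f$ in position $j$, and also in position $i$ if $i\ne0$, and put $1$ elsewhere. The limit \eqref{avg} is then $f$ or $1$, so (iv) fails.
\end{proof}

\section{Degree lowering: the role of equidistribution}\label{low-sec}

The argument in this section is due to Peluse \cite{Peluse}, in the ergodic form given by Frantzikinakis \cite{Fra} and Frantzikinakis--Kuca \cite{FK}. We give the details for our groups.

A \emph{relative eigenfunction} of $H\le\Gamma$ is a $1$-bounded function $\chi$, together with an $H$-invariant measurable map $x\mapsto\lambda_x\in\hat H$, such that $T^\gamma\chi(x)=e(\lambda_x(\gamma))\chi(x)$ for $\gamma\in H$. This class is closed under products, conjugation and translation by $\Gamma$.

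For $1$-bounded $f$, define measures $\sigma_x$ on $\hat H$ by
\[
\E(\Delta_\gamma f|\I_H)(x)=\int e(\xi(\gamma))\,d\sigma_x(\xi).
\]
Let $\lambda_x$ be a largest atom of $\sigma_x$, with ties broken by a Borel ordering and $\lambda_x=0$ if there is no atom. Put $a(x)=\sigma_x(\{\lambda_x\})$. The averages of $e(-\lambda_x(\gamma))T^\gamma f$ over finite subgroups exhausting $H$ converge in $L^2$ to a relative eigenfunction $\chi$. Since $\sigma_x$ has mass at most $1$,
\begin{equation}\label{u2}
\E(f\bar\chi|\I_H)=a,\qquad[f]_{H,H}=\int\sum_\xi\sigma_x(\{\xi\})^2\,d\mu\le\int a\,d\mu .
\end{equation}

\begin{proposition}[Degree lowering]\label{lower}
Fix a $\Gamma$-system, normal polynomials $P_j$ with values in subgroups $\Gamma_j\le\Gamma$, and subgroups $\Sigma_j\le\hat\Gamma_j$, for $1\le j\le k$. Assume the following.
\begin{itemize}
\item[(a)] There is an $s\ge2$ such that for each $\delta>0$ there is a $\delta'>0$ with this property: if the $f_j$ are $1$-bounded and $|\Lambda(f_0,\dots,f_k)|\ge\delta$, then $\|f_j\|_{U^s(\Gamma_j)}\ge\delta'$ for all $j\ge1$.
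\item[(b)] For each $\delta>0$ there are finite groups $\Xi_j\le\Sigma_j$ with this property: for all relative eigenfunctions $(\chi_j,\lambda_j)$ of $\Gamma_j$, almost every $x$ with $\prod_j\chi_j(x)\ne0$ and $|\m_ne(\sum_j\lambda_{j,x}(P_j(n)))|\ge\delta$ satisfies $\lambda_{j,x}\in\Xi_j$ for all $j$.
\end{itemize}
If $\Lambda(f_0,\dots,f_k)\ne0$, then any one $f_j$ with $j\ge1$ can be replaced by a bounded $\Gamma_j$-eigenfunction with eigenvalue in $\Sigma_j$, in such a way that $\Lambda$ remains non-zero.
\end{proposition}

\begin{proof}
Suppose that $|\Lambda(f_0,\dots,f_m,\chi_{m+1},\dots,\chi_k)|\ge\delta$, where the $f_j$ are $1$-bounded and $(\chi_j,\lambda_j)$ is a relative eigenfunction of $\Gamma_j$. We prove two assertions by induction on $m$. In both, the number $\delta'>0$ and the finite groups $\Xi_j\le\Sigma_j$ depend on $\delta$ but not on the functions.
\begin{itemize}
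\item[$(S_m)$] For each $j>m$, the set where $\chi_j(x)\ne0$ and $\lambda_{j,x}\in\Xi_j$ has measure at least $\delta'$.
\item[$(R_m)$] If $m\ge1$, then $f_m$ can be replaced by a $1$-bounded eigenfunction with eigenvalue in $\Xi_m$ so that $|\Lambda|\ge\delta'$.
\end{itemize}
The proposition is $(R_k)$, up to relabelling. When $m=0$, dominated convergence gives
\[
\Lambda=\int f_0\prod_j\chi_j\cdot\m_ne\Bigl(\sum_j\lambda_{j,x}(P_j(n))\Bigr)d\mu,
\]
so $(S_0)$ follows from (b). Also $(R_m)$ and $(S_{m-1})$ imply $(S_m)$. It remains to deduce $(R_m)$ from $(S_{m-1})$.

Put $H=\Gamma_m$ and let $F$ be the dual function at position $m$. Placing $\bar F$ in that position gives $\Lambda=\|F\|_2^2\ge\delta^2$. So $\|F\|_{U^s(H)}$ is bounded below, by (a). Writing $H^{(r)}$ for $r$ copies of $H$, we shall show that for $r\ge0$ and $\theta>0$,
\begin{equation}\label{drop}
[F]_{H^{(r+2)}}\ge\theta\quad\Longrightarrow\quad[F]_{H^{(r)},\,\Xi^\perp}\ge\theta',
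\end{equation}
where $\theta'>0$ and the finite group $\Xi\le\Sigma_m$ do not depend on the functions.

This suffices. For $r\ge1$, Lemma \ref{basic}(iii) replaces $\Xi^\perp$ by $H$, so we can iterate \eqref{drop} until we reach a lower bound for $\|\E(F|\I_{\Xi^\perp})\|_2$. One of the projections $F_\xi$ of $F$ to the eigenspaces with $\xi\in\Xi$ then has large norm, and $\bar F_\xi$ is the function required in $(R_m)$.

To prove \eqref{drop}, let $W\le H$ be finite. For $h\in W^r$ let $\sigma_{h,x},\lambda_{h,x},a_h,\chi_h$ be the objects in \eqref{u2} for $f=\Delta_hF$. Multiply $\chi_h$ by the indicator of the $H$-invariant set $\{a_h\ge\theta/2\}$. Then
\[
\E_h\int\Delta_hF\cdot\bar\chi_h\,d\mu\ge\theta/2 .
\]
Apply Lemma \ref{inter} with $N=0$. Positions $m,\dots,k$ now hold relative eigenfunctions, so $(S_{m-1})$ applies. It gives $\theta_1>0$ and $\Xi$, independent of $W$, such that
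\[
a_{h^0}(x)\ge\theta/2\quad\text{and}\quad\sum_\omega(-1)^{|\omega|}\lambda_{h^\omega,x}\in\Xi
\]
on a set of triples $(x,h^0,h^1)$ of measure at least $\theta_1$.

Fix a suitable $h^1$ and write $h=h^0$. On a set of pairs $(x,h)$ of measure at least $\theta_1$, we have $a_h(x)\ge\theta/2$ and $\lambda_{h,x}\in\tau_{h,x}+\Xi$. Here $\tau_{h,x}$ is $H$-invariant in $x$ and is a sum of terms each independent of some $h_a$; it is zero if $r=0$. For every finite $W'\le\Xi^\perp$ it follows that
\[
\E_{\gamma\in W'}\E_h\int\Delta_h\Delta_\gamma F\cdot e(-\tau_{h,x}(\gamma))\,d\mu=\E_h\int\sigma_{h,x}(\tau_{h,x}+W'^\perp)\,d\mu\ge\theta\theta_1/2 .
\]
If $r\ge1$, we remove the phase with \eqref{boxcs}. In all cases $[F]_{W^{(r)},W'}\ge(\theta\theta_1/2)^{2^r}$. Taking the infimum over $W$ and $W'$ proves \eqref{drop}.
\end{proof}

\section{Joint ergodicity and large intersections}\label{app-sec}

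\begin{proof}[Proof of Theorem \ref{je}]
Assume (i) and (ii). By (ii), each $T^{P_j(n)}$ is ergodic. Hence every $\langle P_i-P_j\rangle$, $0\le i<j\le k$, acts ergodically. By Lemma \ref{basic}(ii), the seminorms in Theorem \ref{main} are Gowers--Host--Kra seminorms of the full action. This gives hypothesis (a) of Proposition \ref{lower} with $\Gamma_j=R^D$.

Since $X$ is ergodic, relative eigenfunctions are ordinary eigenfunctions. Applying (ii) to their tensor product gives hypothesis (b) with $\Sigma_j=\{0\}$.

Suppose that $\int f_j\,d\mu=0$ for some $j$ but $A(f_1,\dots,f_k)\ne0$. By Proposition \ref{lower} we can replace the other $f_i$, $i\ge1$, by constants one at a time, keeping the limit non-zero. This contradicts the ergodicity of $T^{P_j(n)}$. Joint ergodicity follows by multilinearity.

Conversely, assume joint ergodicity. Take all functions but two equal to $1$ and integrate. This shows that the averages of $T^{P_i(n)-P_j(n)}f$ tend weakly to $\int f\,d\mu$. They converge in norm, so (i) holds.

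For (ii), let $P=(P_1,\dots,P_k)$ and let $(R^D)^k$ act on $X^k$ coordinatewise. The limit of the averages of $T^{P(n)}$ is the spectral multiplier $\xi\mapsto\m_ne(\xi(P(n)))$. By Lemma \ref{weyl}, it vanishes unless the restriction of $\xi$ to $K(P)$ lies in a countable set. So it annihilates every function orthogonal to the eigenfunctions of $K(P)$.

These eigenfunctions lie in the closed span of the products $\chi_1\otimes\dots\otimes\chi_k$, where $\chi_j$ is an eigenfunction for the $j$-th projection of $K(P)$. That projection contains $\langle P_j\rangle$ and so acts ergodically. Its eigenspaces are thus one-dimensional, and $\chi_j$ is an $R^D$-eigenfunction of constant modulus. If its eigenvalue is $\xi_j$ and the $\xi_j$ are not all zero, joint ergodicity gives $\m_ne(\sum_j\xi_j(P_j(n)))=0$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{indep}]
Regard $T_1,\dots,T_k$ as an action of $R^k$. Let $\Gamma_j$ be the $j$-th coordinate subgroup, and regard $P_j$ as taking values in $\Gamma_j$. Write $(P_1,\dots,P_k)=\sum_r\phi_r(n^r)$ in normal form.

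Suppose that the $P_j$ are independent. Each $\langle P_i-P_j\rangle$ with $i\neq j$ then contains a finite index subgroup of $\Gamma_j$. So Theorem \ref{main} and Lemma \ref{basic} give hypothesis (a) of Proposition \ref{lower}.

The map $\xi\mapsto(\xi\circ\phi_r)_r$ on $\hat R^k$ has finite kernel. Hence only countably many $\xi$ have all $\xi\circ\phi_r$ rational. Let $\Sigma$ be the group generated by their coordinates. By Lemma \ref{weyl}, for each $\delta>0$ only finitely many $\xi$ satisfy $|\m_ne(\sum_j\xi_j(P_j(n)))|\ge\delta$, and they lie in $\Sigma^k$. This gives hypothesis (b) with $\Sigma_j=\Sigma$.

If $A(f_1,\dots,f_k)\ne0$, Proposition \ref{lower} lets us replace all $f_i$ with $i\ne j$ by eigenfunctions. By the spectral theorem, the spectral measure of $f_j$ for $T_j$ then charges the countable set $\Sigma$. Hence $\E(f_j|\Kr_\Sigma(T_j))\ne0$, and the stated property follows by linearity.

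If the $P_j$ are not independent, the annihilator of $\langle(P_1,\dots,P_k)\rangle$ is uncountable. Given a countable $\Sigma$, choose $\xi$ in this annihilator with some $\xi_j\notin\Sigma$. Let $T_i^a$ act on $\F_p^k$ by adding $\xi_i(a)$ to the $i$-th coordinate, and put $f_i(x)=e(x_i)$. Every average equals $\prod_if_i$, but $\E(f_j|\Kr_\Sigma(T_j))=0$.

Under the hypotheses of the last part, $\phi_r(a)=ac_r$ for vectors $c_r\in R^k$ that span $\F_q(t)^k$. For each $g\ne0$, the group $\sum_r\phi_r(gR)$ therefore contains $(g'R)^k$ for some $g'\ne0$. Independence follows from Lemma \ref{weyl}, and all elements of $\Sigma$ are rational.
\end{proof}

\begin{proof}[Proof of Corollary \ref{khin}]
Let $c(n)$ be the measure of the intersection, and let $\Sigma$ be as in Theorem \ref{indep}. For a finite group $\Xi\le\Sigma$ put $u_j=\E(1_B|\Kr_\Xi(T_j))$. Choose $\Xi$ so large that $\|u_j-\E(1_B|\Kr_\Sigma(T_j))\|_2<\eps/(2k)$ for all $j$, and let
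\[
S=\{n\in V:P_j(n)\in\Xi^\perp\text{ for all }j\}.
\]
The indicator of $S$ is the average over $\xi\in\Xi^k$ of $e(\sum_j\xi_j(P_j(n)))$. So $S$ has the same density $d(S)$ along all F{\o}lner sequences. As an $\F_p$-valued function on $R_\ell^\nu$, this indicator is a polynomial of bounded degree that is non-zero at $0$. The minimum distance bound for Reed--Muller codes gives $d(S)>0$.

Fix $\xi\in\Xi^k$, and apply Theorem \ref{indep} to the product of $X$ with the rotation on $\F_p^k$ defined by $\xi$, as in the previous proof. Multiplying $f_j$ by $e(x_j)$ translates its spectral measure by $\xi_j\in\Sigma$. Hence the conclusion of Theorem \ref{indep} also holds for averages weighted by $e(\sum_j\xi_j(P_j(n)))$, and therefore for averages weighted by $1_S$.

For $n\in S$ we have $T_j^{P_j(n)}u_j=u_j$. Thus, along every F{\o}lner sequence,
\[
\lim_{\ell\to\infty}\E_{n\in\Psi_\ell}1_S(n)c(n)\ge d(S)\Bigl(\int1_B\prod_ju_j\,d\mu-\frac\eps2\Bigr)\ge d(S)\Bigl(\mu(B)^{k+1}-\frac\eps2\Bigr).
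\]
The last step is Chu's inequality \cite{Chu}: for bounded $f\ge0$ and any sub-$\sigma$-algebras $\mathcal B_j$, one has $\int f\prod_{j=1}^k\E(f|\mathcal B_j)\,d\mu\ge(\int f\,d\mu)^{k+1}$.

If the set in the corollary were not syndetic, its complement would contain a translate of every $R_\ell^\nu$. These translates would form a F{\o}lner sequence violating the bound above.
\end{proof}

\appendix

\section{Box seminorms}

The material here is standard; see \cite{Host,TZ} for background. It is especially simple in our setting, because $\Gamma$ is a union of finite subgroups.

We use two forms of the Cauchy--Schwarz--Gowers inequality. Let $\HH$ be a list of $s\ge1$ finite subgroups. If $u_h$ and $b_{a,h}$ are complex numbers, with $|b_{a,h}|\le1$ and $b_{a,h}$ independent of $h_a$, then
\begin{equation}\label{boxcs}
\Bigl|\E_{h\in\HH}\,u_h\prod_{a=1}^sb_{a,h}\Bigr|^{2^s}\le\E_{h^0,h^1\in\HH}\,\square u .
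\end{equation}
When $u_h=T^{\one\cdot h}f(x)$, the right side integrates to $[f]_\HH$. For bounded functions $f_\omega$,
\begin{equation}\label{gcs}
\Bigl|\E_{h\in\HH}\int\prod_{\omega\in\{0,1\}^s}T^{\omega\cdot h}f_\omega\,d\mu\Bigr|\le\prod_\omega\|f_\omega\|_\HH .
\end{equation}
In particular $\|\cdot\|_\HH$ is a seminorm. It is invariant under translation, conjugation, and permutation of the entries of $\HH$.

\begin{lemma}[Monotonicity]\label{basic}
Let $\HH$ be a list of subgroups, non-empty in (i) and (iii).
\begin{itemize}
\item[(i)] $[f]_\HH^2\le[f]_{\HH,H}$.
\item[(ii)] If $\I_H\subseteq\I_{H'}$, for instance if $H'\le H$, then $[f]_{\HH,H}\le[f]_{\HH,H'}$.
\item[(iii)] If $H'\le H$ has finite index, then $[f]_{\HH,H'}\le|H/H'|\,[f]_{\HH,H}$.
\end{itemize}
\end{lemma}

\begin{proof}
We may take the entries of $\HH$ finite. Then $[f]_{\HH,H}=\E_{h\in\HH}\|\E(\Delta_hf|\I_H)\|_2^2$, which gives (i) and (ii). For finite $W\le H$, the quantity $[f]_{\HH,W}$ is the average of the non-negative numbers $[\Delta_wf]_\HH$, $w\in W$. Restricting to $W\cap H'$ gives (iii).
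\end{proof}

\begin{lemma}[Linear averages]\label{linear}
Let $L_1,\dots,L_s\colon V\to\Gamma$ be homomorphisms, $\m$ an invariant mean on $V$, and $f,g_1,\dots,g_s$ $1$-bounded. Then
\[
\Bigl|\m_n\int f\prod_aT^{L_a(n)}g_a\,d\mu\Bigr|\le\|f\|_{L_1(V),\dots,L_s(V)} .
\]
\end{lemma}

\begin{proof}
Let $W\le V$ be finite. Translate by $-L_s(n)$ and remove $g_s$ by \eqref{vdc}. The square of the left side is then at most an average, over $h\in W$, of similar expressions with $s-1$ homomorphisms and with $\overline{\Delta_{L_s(h)}f}$ in place of $f$. For $s=1$ this average equals $[f]_{L_1(W)}$. In general, induction and Jensen's inequality give the bound $\|f\|_{L_1(W),\dots,L_s(W)}$. Now let $W$ exhaust $V$.
\end{proof}

For a list $\HH$ of finite subgroups, let $\D_\HH$ be the closed convex hull in $L^2$ of the functions $\E_{h\in\HH}\prod_{\omega\ne0}T^{\omega\cdot h}b_\omega$ with $1$-bounded $b_\omega$. Splitting into cosets shows that $\D_\HH$ shrinks as the subgroups grow. For a general list, let $\D_\HH$ be the intersection of the sets $\D_{\HH'}$ over lists $\HH'$ of finite subgroups of its entries.

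\begin{lemma}[Structured functions]\label{dual}
The set $\D_\HH$ contains the $1$-bounded constants, is closed under products and conjugation, and is contained in $\D_{\HH,\KK}$. Every $D\in\D_\HH$ satisfies $|\int gD\,d\mu|\le\|g\|_\HH$. If $g$ is $1$-bounded, then $\int gD\,d\mu=[g]_\HH$ for some $D\in\D_\HH$.
\end{lemma}

\begin{proof}
Suppose first that the subgroups are finite. The substitution $h'=h+c$ writes a product of two generators as an average over $c$ of generators. The inequality is \eqref{gcs}, and the other claims are immediate. The general case follows by taking intersections, and a weak limit point for the last claim.
\end{proof}

The next lemma is a version of the usual decomposition theorem; compare \cite{Gowers}.

\begin{lemma}[Regularity]\label{reg}
For every $\eps>0$ and $\eta\colon\mathbb N\to(0,1)$ there is an $M_0$ with the following property. For every system, list $\HH$ and $1$-bounded $F$, there are $M\le M_0$ and a decomposition $F=G+G'+2g$ such that
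\[
G\in M\D_\HH,\quad|G|,|g|\le1,\quad|G'|\le2,\quad\|G'\|_2\le\eps,\quad[g]_\HH\le\eta(M).
\]
\end{lemma}

\begin{proof}
Let $G_M$ be the nearest point to $F$ in the closed convex set of $1$-bounded elements of $M\D_\HH$, and put $d_M=\|F-G_M\|_2^2\le1$. By convexity, $\|G_{M'}-G_M\|_2^2\le d_M-d_{M'}$ for $M'\ge M$.

Suppose that $[(F-G_M)/2]_\HH>\theta$, where $0<\theta<1$. Lemma \ref{dual} gives $D\in\D_\HH$ with $\|F-G_M-2\theta D\|_2^2\le d_M-4\theta^2$. Composing $G_M+2\theta D$ with the nearest point retraction onto the unit disc does not increase its distance from $F$. Approximate this retraction uniformly on $\{|z|\le3\}$ by a polynomial in $z,\bar z$ that is $1$-bounded there. By Lemma \ref{dual}, we obtain $d_{M'}\le d_M-\theta^2$ for some $M'$ depending only on $M$ and $\theta$.

This can happen at most $\theta^{-2}$ times in succession. Starting from $M_1=1$, we can therefore find $M_{i+1}\ge M_i$, bounded in terms of $M_i$ and $\eta$, with $[(F-G_{M_{i+1}})/2]_\HH\le\eta(M_i)$. Some $i\le\eps^{-2}+1$ has $d_{M_i}-d_{M_{i+1}}\le\eps^2$. Take $M=M_i$, $G=G_{M_i}$ and $G'=G_{M_{i+1}}-G_{M_i}$.
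\end{proof}

Concatenation of box seminorms is due to Tao and Ziegler \cite{TZ}. The following quantitative form and its proof are adapted from Kuca \cite{Kuca} and Kravitz--Kuca--Leng \cite{KKL}.

\begin{lemma}[Concatenation]\label{concat}
For all $s,\kappa\ge1$ there are $C$, $M$ and a finite list of pairs $(j,J)$, with $1\le j\le s$, $J\subseteq\{1,\dots,M\}$ and $|J|\ge\kappa$, such that the following holds. For every finite set $I$, all subgroups $A_{i,j}\le\Gamma$ and every $1$-bounded $f$,
\[
\bigl(\E_{i\in I}[f]_{A_{i,1},\dots,A_{i,s}}\bigr)^C\le\E_{i_1,\dots,i_M\in I}\,[f]_{(\sum_{l\in J}A_{i_l,j})_{(j,J)}} .
\]
\end{lemma}

\begin{proof}
By taking limits we may assume that all subgroups are finite. We first show that for subgroups $A_i$ and lists $\BB_i$ of length $r\ge0$,
\begin{equation}\label{one}
\bigl(\E_i[f]_{A_i,\BB_i}\bigr)^{2^{2r+1}}\le\E_{i,i'}[f]_{A_i+A_{i'},\BB_i,\BB_{i'}} .
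\end{equation}
The average on the left equals
\[
\int f\cdot\E_i\E_{a\in A_i}\E_{b\in\BB_i}T^a\bar f\prod_{\omega\ne0}T^{\omega\cdot b}\cj^{|\omega|}(f\cdot T^a\bar f)\,d\mu .
\]
Remove the first factor by Cauchy--Schwarz, which doubles $i$, $a$ and $b$. For $r=0$ this is \eqref{one}. For $r\ge1$ and fixed $i,i',a,a'$, the average over $b,b'$ has the form \eqref{gcs}, with $T^a\bar f\cdot T^{a'}f$ at the origin and $1$-bounded functions elsewhere. It is thus at most $\|\Delta_{a'-a}f\|_{\BB_i,\BB_{i'}}$ in modulus, and \eqref{one} follows from Jensen's inequality.

Next consider a list depending on $i$, with $s$ \emph{active} entries $A_{i,j}$ and any number of \emph{passive} entries $B_{i,l}$. We claim that a power of its average is at most an average over several independent copies $i_a$ of $i$, in which every entry is of the form $A_{i_a,j}+A_{i_b,j}$ with $a\ne b$, or $B_{i_a,l}$. The power and the pattern depend only on the numbers of entries.

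This is trivial for $s=0$. For $s\ge1$, apply \eqref{one} to the entry $A_{i,s}$. Now fix $i$, and absorb the entries independent of $i'$ into the function, using $[f]_{\HH,\HH'}=\E_{h\in\HH}[\Delta_hf]_{\HH'}$. Apply the induction hypothesis in $i'$, with $A_{i',1},\dots,A_{i',s-1}$ active, and then Jensen's inequality. Finally fix the resulting copies of $i'$ and do the same in $i$. This proves the claim.

With no passive entries, the claim is the lemma for $\kappa=2$. Applying it again to the resulting list, with $I^M$ as the index set, doubles each $|J|$. Iteration gives the general case.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} E.~Ackelsberg and V.~Bergelson, \emph{A note on polynomial equidistribution and recurrence in finite characteristic}, arXiv:2603.22143.

\bibitem{BB} D.~Berend and V.~Bergelson, \emph{Jointly ergodic measure-preserving transformations}, Israel J. Math. 49 (1984).

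\bibitem{PET} V.~Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem{BL} V.~Bergelson and A.~Leibman, \emph{A Weyl-type equidistribution theorem in finite characteristic}, Adv. Math. 289 (2016).

\bibitem{BLM} V.~Bergelson, A.~Leibman, and R.~McCutcheon, \emph{Polynomial Szemer\'edi theorems for countable modules over integral domains and finite fields}, J. Anal. Math. 95 (2005).

\bibitem{BTZ} V.~Bergelson, T.~Tao, and T.~Ziegler, \emph{An inverse theorem for the uniformity seminorms associated with the action of $\F_p^\infty$}, Geom. Funct. Anal. 19 (2010).

\bibitem{BTZ2} V.~Bergelson, T.~Tao, and T.~Ziegler, \emph{Multiple recurrence and convergence results associated to $\F_p^\omega$-actions}, J. Anal. Math. 127 (2015).

\bibitem{BF} A.~Best and A.~Ferr\'e Moragues, \emph{Polynomial ergodic averages for certain countable ring actions}, Discrete Contin. Dyn. Syst. 42 (2022).

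\bibitem{CGSS} P.~Candela, D.~Gonz\'alez-S\'anchez, and B.~Szegedy, \emph{On measure-preserving $\F_p^\omega$-systems of order $k$}, arXiv preprint.

\bibitem{Chu} Q.~Chu, \emph{Multiple recurrence for two commuting transformations}, Ergodic Theory Dynam. Systems 31 (2011).

\bibitem{DFKS} S.~Donoso, A.~Ferr\'e Moragues, A.~Koutsogiannis, and W.~Sun, \emph{Decomposition of multicorrelation sequences and joint ergodicity}, Ergodic Theory Dynam. Systems 44 (2024).

\bibitem{DKS} S.~Donoso, A.~Koutsogiannis, and W.~Sun, \emph{Seminorms for multiple averages along polynomials and applications to joint ergodicity}, J. Anal. Math. 146 (2022).

\bibitem{Fra} N.~Frantzikinakis, \emph{Joint ergodicity of sequences}, Adv. Math. 417 (2023).

\bibitem{FKra} N.~Frantzikinakis and B.~Kra, \emph{Ergodic averages for independent polynomials and applications}, J. London Math. Soc. 74 (2006).

\bibitem{FK} N.~Frantzikinakis and B.~Kuca, \emph{Joint ergodicity for commuting transformations and applications to multiple recurrence}, Invent. Math. 239 (2025).

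\bibitem{FK2} N.~Frantzikinakis and B.~Kuca, \emph{Seminorm control for ergodic averages with commuting transformations along pairwise dependent polynomials}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem{Gowers} W.~T. Gowers, \emph{Decompositions, approximate structure, transference, and the Hahn--Banach theorem}, Bull. London Math. Soc. 42 (2010).

\bibitem{Host} B.~Host, \emph{Ergodic seminorms for commuting transformations and applications}, Studia Math. 195 (2009).

\bibitem{HK} B.~Host and B.~Kra, \emph{Convergence of polynomial ergodic averages}, Israel J. Math. 149 (2005).

\bibitem{JST} A.~Jamneshan, O.~Shalom, and T.~Tao, \emph{Polynomial towers and inverse Gowers theory for bounded-exponent groups}, arXiv preprint, 2026.

\bibitem{KKL} N.~Kravitz, B.~Kuca, and J.~Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv preprint, 2024.

\bibitem{Kuca} B.~Kuca, \emph{Multidimensional polynomial patterns over finite fields: bounds, counting estimates and Gowers norm control}, Adv. Math. 448 (2024).

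\bibitem{LL} T.~H. L\^e and A.~Lott, \emph{Bourgain's $L^2$ pointwise ergodic theorem over function fields}, arXiv:2605.28997.

\bibitem{Leibman} A.~Leibman, \emph{Convergence of multiple ergodic averages along polynomials of several variables}, Israel J. Math. 146 (2005).

\bibitem{Peluse} S.~Peluse, \emph{On the polynomial Szemer\'edi theorem in finite fields}, Duke Math. J. 168 (2019).

\bibitem{PP} S.~Peluse and S.~Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024).

\bibitem{TZ} T.~Tao and T.~Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. 2016:13.

\bibitem{Walsh} M.~Walsh, \emph{Norm convergence of nilpotent ergodic averages}, Ann. of Math. 175 (2012).

\bibitem{ZK} P.~Zorin-Kranich, \emph{Norm convergence of multiple ergodic averages on amenable groups}, J. Anal. Math. 130 (2016).

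\end{thebibliography}

\end{document}
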